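\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\D{{\mathbb D}}\def\Z{{\mathbb Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Almost all limbs of the Mandelbrot set have diameter $q^{-2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At the root of the $p/q$-limb of the Mandelbrot set, the $q$-th iterate of $z^2+c$ has a parabolic point of codimension $q$. By the Yoccoz inequality the limb has diameter $O(1/q)$, and Milnor asked whether the right order is $1/q^2$. We prove that the diameter is $1/q^2$ up to a factor $(A\log q)^C$, where $A$ is the largest partial quotient of $p/q$ and $C$ is an absolute constant. The exponent $2$ is therefore correct for almost all limbs, and along the convergents of almost every irrational number and of every algebraic one. The proof is a self-improving estimate for the hyperbolic geometry of the sectors cut out by the periodic rays.
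\end{abstract}

\maketitle

\section{Introduction}

Consider the quadratic family $f(z)=z^2+c$ and its connectedness locus $M$. For $c\notin[0,+\infty)$, let $\alpha$ be the fixed point with $\re\alpha<1/2$, and write its multiplier as
\[2\alpha=e^{\mu},\qquad 0<\im\mu<2\pi,\qquad \ell=\re\mu .\]
Then $c=e^\mu/2-e^{2\mu}/4$, and the main cardioid is the curve $\ell=0$. At $\mu=2\pi ip/q$, the point $\alpha$ is a parabolic point of codimension $q$ of $f^q$. The part of $M$ attached to the cardioid at this parameter is the \emph{limb} $L_{p/q}$.

Ch\'eritat and Rousseau \cite{CR} showed that the bifurcations of a generic one-parameter perturbation of a parabolic point of a vector field are confined to thin cusps. Their stated aim is to understand the corresponding bifurcation loci in discrete dynamics. A local description of this kind holds in a neighborhood whose size depends on the codimension in an uncontrolled way. How large is the whole piece of bifurcation locus born at the parabolic parameter when the codimension tends to infinity? For the quadratic family this is a classical question. The inequality of Pommerenke, Levin and Yoccoz \cite{Po,Le,Hu} gives $\diam L_{p/q}=O(1/q)$, and Milnor \cite{M1} asked whether $\diam L_{p/q}=O(1/q^2)$.

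\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every reduced fraction $p/q=[0;a_1,\dots,a_k]$ with $a_k\geq2$, and with $A=\max a_j$,
\[\frac{1}{(A\log q)^{C}\,q^2}\leq\diam L_{p/q}\leq\frac{(A\log q)^C}{q^2}.\]
\end{theorem}

\begin{corollary}\label{cor:main}\hfill
\begin{enumerate}
\item Among the limbs of denominator $q\geq3$, all but a proportion $O(1/\log q)$ have diameter $q^{-2}$ up to a factor $(\log q)^C$.
\item Let $p_j/q_j$ be the convergents of an irrational $\theta\in(0,1)$. For almost every $\theta$, and for every algebraic $\theta$, we have $\diam L_{p_j/q_j}=q_j^{-2+o(1)}$.
\end{enumerate}
\end{corollary}

This does not fully answer Milnor's question. A logarithmic factor remains, and the upper bound says nothing new when $A$ exceeds a certain fixed power of $q$.

The closest earlier results concern two special regimes. Kapiamba \cite{Ka} used parabolic implosion to prove the bound $O(1/q^2)$ for the limbs $L_{1/q}$, and more generally for continued fractions of bounded length. Near Siegel parameters of periodic type, Dudko, Lyubich and Selinger \cite{DLS} and Dudko and Lyubich \cite{DL} used renormalization to obtain the scaling $1/q^2$ for satellite centers and satellite copies of $M$. A limb also contains all the decorations attached to its satellite copy. To our knowledge, no exponent better than that of the Yoccoz inequality was known for typical limbs. We use neither renormalization nor a priori bounds such as those of \cite{DLZ}.

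Our starting point is the length-area argument of \cite{Po,Le,Hu} on the quotient torus at $\alpha$. It bounds the multiplier by the hyperbolic length of one period of a ray landing at $\alpha$. In the basin of infinity this length is of order $q$. We measure distances instead in the whole sector between two consecutive rays. The difficulty is that the rays might make long excursions which pinch this sector.

In Section~\ref{sec:pcf} we show that postcritically finite parameters stay away from the cardioid. In Section~\ref{sec:wake} we state the main estimate. We also reduce distances in the critical sector to distances between certain preimages of $\alpha$; the chains involved resemble the chains of drops of Petersen \cite{Pe}. In Section~\ref{sec:model} we compare $f$ with a polynomial whose fixed point is attracting. Following orbits holomorphically over a parameter region without collisions is an idea taken from parabolic explosion \cite{BC}. In Section~\ref{sec:size} we show that a bound on distances in the sector limits the number of rays that can take part in an excursion. This leaves room for short paths between preimages of $\alpha$, and hence improves the initial bound.

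Throughout, $C$ denotes absolute constants, and $c_j=f^j(0)$. Hyperbolic metrics have curvature $-1$, and $d_\Omega$ is the hyperbolic distance in $\Omega$.

\section{Study of the postcritically finite parameters}\label{sec:pcf}

\begin{proposition}\label{prop:pcf}
There is $\kappa>0$ with the following property. If the set $\{c_j\}_{j\geq1}$ has at most $n$ elements, $n\geq2$, then the multiplier $\lambda$ of any repelling fixed point satisfies $\log|\lambda|\geq\kappa/(n^2\log n)$.
\end{proposition}

\begin{proof}
We may assume $c\neq0,-2$. Then the canonical orbifold of $f$ is hyperbolic, has area less than $2\pi n$, and its cone points have order $2$. Let $\varpi:\D\to\C$ be its universal covering, with $\varpi(0)$ the fixed point. The inverse of $f$ lifts \cite[\S19]{M3}: there is $g:\D\to\D$ with $f\circ\varpi\circ g=\varpi$, $g(0)=0$ and $1/|\lambda|\leq|g'(0)|<1$. Write $g'(0)=e^{-l+i\theta}$, and suppose that $l<\kappa/(n^2\log n)$.

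We first find an iterate of $g$ close to the identity. The function $g(\zeta)/\zeta$ is bounded by $1$ and has no zero in $|\zeta|<e^{-l}$. The Herglotz formula for its logarithm gives a measure $\nu$ of mass $l$ on $|x|=e^{-l}$ such that
\[|g(\zeta)-e^{i\theta}\zeta|\leq2\int\frac{d\nu(x)}{|x-\zeta|}.\]
Let $\eta$ be a small absolute constant, let $s=\eta/n$, and let $k\geq1$ be least with $|e^{ik\theta}-1|\leq\eta s$. The points $e^{ij\theta}$, $0\leq j<k$, are $\eta s$-separated. Hence, for $|\zeta|\leq1-s$,
\[\sum_{j<k}\frac1{|x-e^{ij\theta}\zeta|}\leq\frac{C\log(1/s)}{\eta s}.\]
If $\kappa$ is small in terms of $\eta$, induction on $j\leq k$ gives
\[|g^j(\zeta)-e^{ij\theta}\zeta|\leq \frac{Cl\log(1/s)}{\eta s}\leq\eta s.\]
So $g^k$ moves points by $O(\eta)$ on the hyperbolic ball of radius $\log(n/\eta)$ about $0$.

Let $\gamma$ be a deck transformation for which $2r=d_\D(0,\gamma0)$ is positive and minimal. Comparing areas, $r\leq\log n+C$. For $\eta$ small, $g^k$ therefore has an inverse $O(\eta)$-close to the identity on the ball of radius $r+5$. Let $B$ be the ball of radius $3$ about the midpoint of $[0,\gamma^{-1}0]$. On $B$ the map $\gamma'=g^{-k}\gamma g^k$ is $O(\eta)$-close to $\gamma$, and
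\[\varpi\gamma'=f^k\varpi\gamma g^k=f^k\varpi g^k=\varpi.\]
Thus $\gamma'$ is a deck transformation, and $g^k\gamma'=\gamma g^k$ on $\D$.

If $r\geq1$, then $\gamma^{-1}\gamma'$ moves a point at distance $r-1$ from $0$ by less than $1$, so $d_\D(\gamma0,\gamma'0)<2r$. If $r<1$, then $\gamma'0=g^{-k}(\gamma0)$ is within $O(\eta r)$ of $\gamma0$. In both cases minimality gives $\gamma'0=\gamma0$. So $\gamma0$ is a second fixed point of $g^k$, contradicting the Schwarz lemma.
\end{proof}

\begin{lemma}\label{lem:arc}
The limb $L_{p/q}$ contains an arc which starts at its root, satisfies $|\mu-2\pi ip/q|\leq2\log2/q^2$ throughout, and ends at a point where $\ell\geq\kappa/(q^2\log q)$.
\end{lemma}

\begin{proof}
Take the arc of the satellite component on which the attracting $q$-cycle has multiplier $\rho\in[0,1)$. Proposition~\ref{prop:pcf} applies at $\rho=0$. The other estimate is classical. On a component of the immediate basin, $f^q$ is conjugate to $z(z+\rho)/(1+\rho z)$, whose multiplier at $1$ is at most $2$. The basin therefore gives an annulus of modulus at least $\pi/\log2$ in the torus $\C/(\Z\mu+2\pi i\Z)$, in the class of some $v\in q\mu+2\pi i\Z$. This modulus is at most $2\pi\ell/|v|^2$, and $q\ell\leq|v|$. Hence $|v|\leq2\log2/q$, and $v=q\mu-2\pi ip$ by continuity from the root.
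\end{proof}

\section{Parameters on the edge of a wake}\label{sec:wake}

\subsection{Definitions}

We say that $p/q$ has \emph{type} $A\geq2$ if it has a continued fraction expansion with all partial quotients at most $A$. The usual estimates on convergents then give, in $\Z/q\Z$:
\begin{gather}
\text{$mp$ is at distance at least $q/(2Am)$ from $0$, for $0<m<q$;}\label{eq:sep}\\
\text{$k\leq q$ consecutive multiples of $p$ leave gaps of length at most $3Aq/k$.}\label{eq:gap}
\end{gather}

We use the following facts from \cite{DH,M2}. The $p/q$-\emph{wake} is bounded by two parameter rays whose angles differ by $w=1/(2^q-1)$. For $c$ in the wake, $q$ smooth external rays land at $\alpha$ and are permuted by $f$. We call them simply \emph{the rays}. They cut the plane into open \emph{sectors} $S_i$, $i\in\Z/q\Z$, in cyclic order, with $0\in S_0$ and $c\in S_p$. For $i\neq0$ the map $f:S_i\to S_{i+p}$ is conformal. The two rays bounding a sector are its \emph{walls}. A point has \emph{index} $i$ if it lies in $S_i$ or on its first wall.

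For $0\leq m<q$, the sector $S_{-mp}$ is said to have \emph{generation} $m$. It contains $c_{q-m}$, and we denote by $G_m:S_0\to S_{-mp}$ the inverse of $f^m$. Its arc of external angles has length $2^{-m}(1+w)/2$. In particular,
\begin{equation}\label{eq:width}
\text{the sectors of generation greater than $k$ have total width less than $2^{-k}$.}
\end{equation}

A point has \emph{depth} $k$ if its Green potential is $2^{-k}$. From now on $q\geq20$, the parameter $c$ lies in the wake but not in $M$, and the depth $d$ of the critical point satisfies
\begin{equation}\label{eq:d}
q+10\leq d\leq2q+11.
\end{equation}
The B\"ottcher coordinate is defined at depths less than $d$. A \emph{box} is a rectangle in the coordinates (depth, angle).

Let $\gamma_j$ be the closed arc of external ray from $c_j$ to infinity, and let
\[U=\C\setminus(\gamma_1\cup\dots\cup\gamma_q),\qquad S^*=S_0\setminus\gamma_q.\]
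If the arc of $S_0$ is $(t,t+\frac{1+w}2)$, then $\gamma_1$ has angle $2t+xw$ with $0<x<1$. The curve $f^{-1}(\gamma_1)$ has angles $t+\frac{xw}2$ and $t+\frac{xw}2+\frac12$, so it lies in $S_0$. It cuts the plane into two halves $H\ni\alpha$ and $-H$. Since $\gamma_q$ has angle $t+\frac{xw}2+\frac x2$, we have
\[\C\setminus S_0\subset H,\qquad\gamma_q\subset-H\subset S_0.\]
Thus the branch $G$ of $f^{-1}$ fixing $\alpha$ maps $U$ into $U\cap H$. It permutes the rays, $G^m=G_m$ on $S^*$ for $m<q$, and $G^q(S^*)\subset S^*$.

Label the walls of $S_0$ by $+$ and $-$, the wall $+$ being the one closer in angle to $\gamma_q$. For an integer $0\leq k\leq d-2$, let $y_k^\pm\in S_0$ be the point of depth $k$ at angular distance $2^{-k-2}$ from the wall $\pm$. Put $o=y_0^-$ and
\[E(k)=1+\max_{j\leq k,\ \pm}d_{S_0}(o,y_j^\pm).\]
Consider two points of depth $k+O(1)$ whose angles differ by $O(2^{-k})$, and lie in the arc of $S_0$ at distance at least $2^{-k}/C$ from its ends. Comparison with a box shows that they are at bounded distance in $S_0$. In particular,
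\begin{equation}\label{eq:step}
E(0)\leq C,\qquad E(k+1)\leq E(k)+C.
\end{equation}

Let $x$ tend to $0$ or $1$ with $d$ fixed. Then $\gamma_q$ converges to the wall $+$ on bounded sets, so $d_{S_0}(o,\gamma_q)\to\infty$. The following condition therefore holds for $x$ close enough to $0$ or $1$.

\begin{definition}
We call $c$ an \emph{edge parameter} if \eqref{eq:d} holds, $\min(x,1-x)<2^{-d}$, and $d_{S^*}(o,y_k^\pm)\leq E(k)$ for all $k$ and both signs.
\end{definition}

\subsection{Statement}

\begin{proposition}[Main estimate]\label{prop:main}
Let $p/q$ have type $A$, and let $c$ be an edge parameter of its wake. Suppose that, for an integer $n\geq3$,
\begin{equation}\label{eq:hyp}
\frac1{n^2\log^4n}\leq\ell\leq\frac1{n^2\log^2n},\qquad\Bigl|\mu-2\pi i\frac pq\Bigr|\leq\frac{A^4\log n}{n^2}.
\end{equation}
Then $q\leq n(A\log n)^C$.
\end{proposition}

The proof is completed in Section~\ref{sub:proof}. The rest of this section concerns any edge parameter and does not use \eqref{eq:hyp}.

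\subsection{About distances in the critical sector}

We need a form of the Ahlfors distortion theorem.

\begin{lemma}\label{lem:cut}
In a simply connected domain $\Omega$, the family of cross-cuts separating two points $a,b$ has modulus at most $d_\Omega(a,b)/\pi+1$.
\end{lemma}

\begin{proof}
Take $\Omega=\{|\im z|<\pi/2\}$, $a=0$ and $b=d_\Omega(a,b)$. Each such cross-cut has length at least $\pi$ in the $\pi/2$-neighborhood of $[a,b]$, whose area is $\pi b+\pi^3/4$.
\end{proof}

\begin{lemma}\label{lem:E}
Let $2\leq N<q$.
\begin{enumerate}
\item For $N\leq k\leq q$, we have $E(k)\leq CA^2(k/N)E(N)$.
\item If $d_H(\alpha,G_m(-\alpha))\leq K$ for $1\leq m\leq N$, then $E(N)\leq CA^2(K+1)\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Distances are taken in $S_0$. A \emph{copy of generation $m$} is a domain $\Sigma\subset S_0$ which $f^m$ maps conformally onto $S_0$; let $o_\Sigma$ be the preimage of $o$ in it. We say that $\Sigma$ \emph{lines} a wall of $S_0$ down to depth $k\geq m$ if the angle of its corresponding wall is within $2^{1-k}$ of the angle of that wall. Omitting the sign of the wall, the Schwarz lemma and the remark preceding \eqref{eq:step} then give
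\begin{equation}\label{eq:line}
d(y_m,o_\Sigma)\leq C,\qquad d(o_\Sigma,y_k)\leq E(k-m)+C.
\end{equation}

(1) By \eqref{eq:step} we may assume $k<q$. Fix a wall $R$ and put $i=k-N$. Turn away from the ray $f^i(R)$ on the side corresponding to $S_0$, and stop at the first sector of generation $m\leq N$. Since $m+i<q$, this sector contains none of $c_1,\dots,c_i$, so it pulls back conformally under $f^i$. Its pullbacks avoid the rays. By \eqref{eq:width}, one of them is a copy of generation $m+i$ lining $R$ down to depth $k$. Hence $d(y_{m+i},y_k)\leq E(N)+C$.

If $m>N/2$, keep turning until the first sector of generation $m'<m$. In the same way $d(y_{m'+i},y_{m+i})\leq E(N)+C$. The indices of the two sectors differ by at most $3Aq/m$, so $m-m'\geq m/(6A^2)$ by \eqref{eq:sep}. In all cases $y_k$ is within $2E(N)+C$ of some $y_{k'}$ with $k'\leq k-N/(12A^2)$. Repeat until the depth is less than $N$.

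(2) The maps $g_m=-G_m$, $1\leq m\leq N$, are univalent self-maps of $S_0$ with disjoint images. Since $-H\subset S_0$, they move $-\alpha$ by at most $K$. Moreover $g_1$ and $g_2$ move $o$ by at most $C$.

Let $X=d(o,-\alpha)$ and $K'=K+C$. Identify $S_0$ with the strip $|\im z|<\pi/2$ so that $o=0$ and $-\alpha=X$. Let $\theta_m(x)$ be the length of $g_m(S_0)\cap\{\re z=x\}$. If $X>2K'$, Lemma~\ref{lem:cut} in $g_m(S_0)$ gives
\[\int_{K'}^{X-K'}\frac{dx}{\theta_m(x)}\leq\frac X\pi+1,\qquad m=1,2.\]
Since $\theta_1+\theta_2\leq\pi$, we have $1/\theta_1+1/\theta_2\geq4/\pi$, and so $X\leq4K'+\pi$. It follows that $d(o,g_mo)\leq2X+K\leq C(K+1)$ for all $m\leq N$.

Now let $1\leq k\leq N$. Turn outwards from a wall of $S_0$ until the first sector of generation $m\in[1,k]$. By \eqref{eq:sep} and \eqref{eq:gap}, $m\geq k/(6A^2)$. By \eqref{eq:width}, the copy $g_m(S_0)$ lines the other wall down to depth $k$. For that wall, \eqref{eq:line} gives
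\[d(o,y_k)\leq C(K+1)+E(k-m).\]
This applies to both walls, and the recursion ends after $CA^2\log N$ steps.
\end{proof}

\subsection{About the linearizing coordinate}

The Koenigs coordinate of $G$ is univalent on $U$; we write it as $e^\tau$. Its inverse extends to an entire $2\pi i$-periodic function $\psi$ with $\psi(\tau+\mu)=f(\psi(\tau))$. Injectivity of $\psi$ will always be meant modulo $2\pi i$. The additive constant in $\tau$ will be fixed in Lemma~\ref{lem:disk}. Choose a branch of $\tau$ on $S^*$, and put
\[\Lambda=\Z\mu+2\pi i\Z,\qquad b=E(q)/q,\qquad x_0=\re\tau(o).\]

\begin{lemma}\label{lem:lin}\hfill
\begin{enumerate}
\item $q\ell\leq Cb$, and $b\leq C$.
\item The geodesic $\xi$ of $S^*$ from $o$ to $G^q(o)$ has length at most $E(q)$, and $\tau(\xi)$ has diameter at most $Cb$.
\item The map $\psi$ is injective on $\{\re\tau<x_0-Cb\}$ and sends this half-plane into $H$.
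\end{enumerate}
\end{lemma}

\begin{proof}
In the Koenigs coordinate the rays become $q$ disjoint curves from $0$ to $\infty$, permuted by $e^\mu$. Hence $\tau(S^*)$ lies in a topological strip $\Pi$ whose translates by $\Lambda$ tile the plane. The stabilizer of $\Pi$ is generated by a vector $v$ with $\re v=q\ell$, and $\tau\circ G^q=\tau-v$.

In a disk of radius $R\geq|v|$, the strip contains at most $3R/|v|$ points of each $\Lambda$-orbit. Its area in this disk is thus at most $6\pi\ell R/|v|\leq6\pi R/q$. Let $\tau,\tau'\in\Pi$ with $R=|\tau-\tau'|\geq|v|$, and consider the circles about $\tau$ of radii between $R/2$ and $R$. If one of them lies in $\Pi$, the area bound gives $R\leq C/q$. Otherwise they contain a family of cross-cuts separating $\tau$ from $\tau'$, of modulus at least $Rq/C$. By Lemma~\ref{lem:cut},
\begin{equation}\label{eq:strip}
|\tau-\tau'|\geq|v|\quad\Longrightarrow\quad|\tau-\tau'|\leq C\bigl(d_\Pi(\tau,\tau')+1\bigr)/q .
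\end{equation}
Since $G^q(o)=y_q^-$, we get $|v|\leq Cb$. Statements (1) and (2) follow, using \eqref{eq:step}. Also, $\Pi$ contains no disk of radius $Cb$.

For (3) we must control the boundary of $\Pi$. For $k<q$, let $Y$ be the arc of the wall $-$ between depths $k$ and $k+1$, together with the equipotential arc joining it to $y_k^-$. This set lies well inside a box $B$ of bounded shape, which contains a bounded number of points $c_j$. As $f$ is hyperbolic, the pullbacks of $B$ shrink, and they have bounded degree. So the component $\widetilde B$ of $\psi^{-1}(B)$ containing $\tau(Y)$ is a disk mapped properly onto $B$ with bounded degree. Hence $\tau(Y)$ has bounded hyperbolic diameter in $\widetilde B$. A hyperbolic ball of $\widetilde B$ of definite radius about $\tau(y_k^-)$ is mapped into $S_0$, so it lies in $\Pi$. By the Koebe theorem, $\diam\tau(Y)\leq Cb$. With \eqref{eq:strip}, this shows that one period of a boundary curve of $\Pi$ has diameter at most $Cb$. The other boundary curve is a translate of this one.

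Let $k=\lceil d-q\rceil+1\leq q+12$. Join the wall $-$ to $o$ along an equipotential, then $o$ to $y_k^+$ by a geodesic of $S^*$, then $y_k^+$ to the wall $+$ along an equipotential. This path avoids $\gamma_q$, and by the same estimates its $\tau$-image stays within $Cb$ of $\tau(o)$. Extract from it a cross-cut of $S_0$. The side containing $\alpha$ in its boundary has compact closure in $U$. So $\tau$ maps it onto the whole left part of $\Pi$ cut off by the image of the cross-cut. The boundary of the right part lies in $\{\re\tau\geq x_0-Cb\}$, and therefore so does the right part itself.

Finally, let $\re\tau<x_0-Cb$ with a larger $C$. For some $1\leq j\leq q$, the point $\tau+j\mu$ lies in $\overline\Pi$ modulo $2\pi i$, necessarily in the closure of the left part. So $e^\tau$ is the Koenigs coordinate of a point of $G(U)\subset H$. This proves (3).
\end{proof}

\section{A geometric model}\label{sec:model}

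We now assume \eqref{eq:hyp} and put $T=q/n$. We write $X\la Y$ for $X\leq(A\log n)^CY$. By Lemma~\ref{lem:lin}(1), $q\leq Cn^2\log^4n$. Hence $\log q\la1$, and Proposition~\ref{prop:main} holds if $n\la1$ or $T\la1$. \emph{We may thus assume that $n$ and $T$ exceed any prescribed power of $A\log n$.}

From \eqref{eq:sep}, \eqref{eq:gap} and \eqref{eq:hyp} we get two facts. First, nonzero vectors of $\Lambda$ have length $\ga1/n$: use the imaginary part of $j\mu$ when $|j|\leq n/(A\log n)^C$, and the real part otherwise. Since its covolume is $2\pi\ell$, the lattice has covering radius $\la1/n$. Second, when $j$ runs through an interval of length $n/2$ in $[0,n]$, the numbers $j\im\mu$ leave gaps $\la1/n$ modulo $2\pi$.

\subsection{The construction}

Let $\mu_0=-\bar\mu$, and let $f_0$ be the quadratic polynomial with an attracting fixed point of multiplier $e^{\mu_0}$. Regard $\{\re\omega<0\}/2\pi i\Z$, completed by its end at $-\infty$, as a disk. There is a univalent map $\psi_0$ from this disk into the basin with
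\[f_0(\psi_0(\omega))=\psi_0(\omega+\mu_0),\qquad\psi_0(j\mu_0)=f_0^j(0)\quad(j\geq1);\]
see \cite[\S8]{M3}.

Consider the half-plane of logarithms of multipliers with real part less than $\kappa/(25n^2\log5n)$. By Proposition~\ref{prop:pcf}, the fixed point and the first $5n-1$ postcritical points remain distinct there. By S\l odkowski's theorem \cite{Sl}, their motion extends to a holomorphic motion of $\C$ based at $\mu_0$. Lift this motion $3n$ times by the dynamics, and evaluate at $\mu$. We obtain quasiconformal maps $h_0,\dots,h_{3n}$ of $\C$ with
\[f\circ h_j=h_{j+1}\circ f_0 .\]
Each sends the fixed point to $\alpha$ and $f_0^i(0)$ to $c_i$ for $1\leq i\leq n+1$, and they are isotopic relative to these points. Their dilatations are $1+O(1/\log n)$.

We will use three standard properties of $K$-quasiconformal maps with $K\leq2$.
\begin{itemize}
\item On the plane, they take ratios of distances at most $t\geq1$ to ratios at most $Ct^2$.
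\item On the disk, they are uniform quasi-isometries of the hyperbolic metric.
\item On a hyperbolic punctured sphere, those isotopic to the identity move points by a hyperbolic distance that tends to $0$ as $K\to1$, uniformly in the surface (Teichm\"uller).
\end{itemize}

Put $\chi=h_0\circ\psi_0$ and $\Delta_s=\chi(\{\re\omega<-s\})$, a disk containing $\alpha$. Then
\begin{equation}\label{eq:conj}
f^j(\chi(\omega))=h_j\psi_0(\omega+j\mu_0).
\end{equation}
The maps $h_j\psi_0$ are uniformly bounded. Applying $f^{2n}$, we see that
\begin{equation}\label{eq:deep}
\text{for $j\leq n$, the potential is at most $C2^{-2n}$ on the image of $h_j\psi_0$.}
\end{equation}

\begin{lemma}\label{lem:move}
There is $s_0$ with $100n\ell\leq s_0\la1/n$ such that, for $s=-\re\omega\in[s_0,1]$ and all $j$, we have $h_j\psi_0(\omega)=\chi(\omega')$ with $|\omega'-\omega|\leq s/100$.
\end{lemma}

\begin{proof}
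Let $\rho|d\omega|$ be the pullback under $\psi_0$ of the hyperbolic metric of $\C\setminus\{f_0^i(0)\}_{1\leq i\leq n}$. A point of the line $\re\omega=-2n\ell$ is at distance $\la1/n$ from two points $i\mu_0$ with $n/2\leq i\leq n$. These two are at distance $\ga1/n$ from each other and from the imaginary axis. The Koebe theorem and comparison with a twice punctured plane give $\rho\ga n$ on this line.

Choose $s_0$ with $\rho\geq1/s_0$ there. The maximum principle for metrics of curvature $-1$ gives $\rho\geq1/\sinh(s_0-\re\omega)$ on the disk bounded by the line. Now apply Teichm\"uller's estimate to $h_0^{-1}h_j$.
\end{proof}

We take $s_0$ larger than the gaps between the numbers $j\im\mu$ mentioned above.

\subsection{About the linearization disk}

Let $t$ be the Green function of $\Delta_0$ with pole at $\alpha$.

\begin{lemma}\label{lem:green}
There is $s_1=Cs_0$ such that $s/C\leq t\leq Cs$ on $\partial\Delta_s$ for $s\in[s_1,1/2]$.
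\end{lemma}

\begin{proof}
Let $t^*(s)$ be the maximum of $t$ on $\partial\Delta_s$. For $j\leq n$, the map $f^j$ is univalent on $\Delta_0$, and its image contains $\Delta_{2s_0}$ by \eqref{eq:conj} and Lemma~\ref{lem:move}. Comparing Green functions,
\[t(z)\geq t(f^jz)-t^*(2s_0)\qquad(z\in\partial\Delta_s).\]
Given $z$, choose $j$ so that, in the coordinate $\omega$, the point $f^jz$ is within $s/10$ of the point where $t^*(s)$ is attained. Since $\chi$ is a quasi-isometry fixing the centers, $t(f^jz)\geq t^*(s)/C$. For the same reason, $t^*(2s_0)/t^*(s)\to0$ uniformly as $s/s_0\to\infty$. So $t$ is comparable to $t^*(s)$ on all of $\partial\Delta_s$ when $s\geq s_1$. Finally, the modulus of $\Delta_0\setminus\overline{\Delta_s}$ is comparable to $s$, and lies between the extreme values of $t/2\pi$ on $\partial\Delta_s$.
\end{proof}

\begin{lemma}\label{lem:disk}
The coordinate $\tau$ can be normalized so that $\psi$ is injective on $\{\re\tau<0\}$, the disk $D=\psi(\{\re\tau<0\})\cup\{\alpha\}$ lies in $\Delta_{s_1}$, and $|t(\psi(\tau))+\re\tau|\la1/n$ on this half-plane.
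\end{lemma}

\begin{proof}
Work in the Riemann coordinate $\zeta$ of $\Delta_0$, with $|\zeta|=e^{-t}$. For $j\leq n$, write $f^j(\zeta)=\zeta\exp(j\mu+u_j(\zeta))$ on $\Delta_{2s_1}$, with $u_j(0)=0$. By Lemmas~\ref{lem:move} and~\ref{lem:green} and the maximum principle, $|\re u_j|\leq Cs_1$. Hence $|u_j|\leq Cs_1\log(1/s_1)$ for $t\geq Cs_1$.

Let $k$ be the largest denominator of a convergent of $p/q$ with $k\leq n/2$. Then $k\ell\ga1/n$ and $|e^{k\mu}-1|\la1/n$. Choose $\delta\la1/n$ bounding $|e^{k\mu}-1|$, $Cs_1$ and all the $|u_j|$. For $j\leq n/2$ we have
\[u_k\circ f^j-u_k=u_j\circ f^k-u_j .\]
On a circle with $t\in[C\delta,1]$, the right side is $O(\delta^2/t)$ by the Cauchy estimate. Every point of this circle is within $C\delta$ of some $f^j(\zeta)$, for any given $\zeta$ on it. So $u_k$ oscillates by $O(\delta^2/t)$ on the circle. Its mean is zero, so, using the Schwarz lemma for $t>1$,
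\[|u_k|\leq C\delta^2e^{-t}/\min(t,1)\qquad(t\geq C\delta).\]
This is at most $k\ell/2$ for $t\geq\sigma_0$, where $\sigma_0\la1/n$. Thus a branch of $f^{-k}$ maps $\{t\geq\sigma_0\}$ into itself and increases $t$ by at least $k\ell/2$. The Koenigs coordinate is univalent on this disk, and equals
\[\zeta\exp\Bigl(-\sum_{i\geq1}u_k(f^{-ik}\zeta)\Bigr).\]
The sum is at most $C\delta^2\log n/(k\ell)\la1/n$. The image therefore contains a round disk of radius $e^{-\sigma_1}$ with $\sigma_1\la1/n$. Rescale this disk to $\D$.
\end{proof}

In particular $D$ contains none of $c_1,\dots,c_n$, and $o\notin D$ by \eqref{eq:deep}.

\subsection{Cells}

Fix $r\la1/n$ larger than $n\ell$ and than the covering radius of $\Lambda$. An \emph{inner cell} is a set $\psi(B(\tau,r))$ with $\re\tau\leq-3r$.

One more cell joins $D$ to the critical value. By Lemmas~\ref{lem:green} and~\ref{lem:disk}, there is $s_2$ with $s_1\leq s_2\la1/n$ such that
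\[z_1:=\chi(\mu_0-s_2)=\psi(\tau_1),\qquad-1<\re\tau_1<-4r.\]
Let $I$ be the segment $[\mu_0,\mu_0-s_2]$ and $\eta=n\ell/8$. The \emph{critical cell} is
\[\mathcal N=\chi\bigl(\{\re\omega<0,\ \operatorname{dist}(\omega,I)<\eta\}\bigr).\]
It is a disk which avoids $\alpha$ and contains $c_1$ and $z_1$. Since $\chi$ is quasiconformal,
\begin{equation}\label{eq:N}
d_{\mathcal N}(c_1,z_1)\leq C\log(\eta/\ell)+Cs_2/\eta\la1.
\end{equation}

\begin{lemma}\label{lem:cells}
For each cell $Q$ there are annuli $Q_j$, $n/2\leq j\leq n$, such that:
\begin{enumerate}
\item $Q_j$ separates $f^j(Q)$ from $\alpha$ and $\infty$, and has modulus $\ga1$;
\item each point of the plane lies in $\la1$ of the $Q_j$;
\item the potential is at most $C2^{-2n}$ on the $Q_j$;
\item the points $\tau$ with $\re\tau<0$ and $\psi(\tau)\in\bigcup Q_j$ have their real parts in an interval of length $\la1/n$.
\end{enumerate}
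\end{lemma}

\begin{proof}
For an inner cell take $Q_j=\psi(\{\tau':r<|\tau'-\tau-j\mu|<2r\})$. All four properties follow from the bounds on $\Lambda$ and from \eqref{eq:deep}.

For the critical cell take
\[Q_j=h_j\psi_0\bigl(\{\eta<\operatorname{dist}(\omega,I+j\mu_0)<2\eta\}\bigr).\]
Properties (1) and (3) follow from \eqref{eq:conj} and \eqref{eq:deep}. By Lemma~\ref{lem:move} the $Q_j$ avoid $\Delta_{4s_2}$, which gives (4).

For (2), let $r_j$ be the distance from $c_{j+1}$ to the nearest other point among $c_1,\dots,c_{n+1}$. Apply the Koebe theorem to $\psi_0$, then the distortion of ratios to $h_j$. This shows that $Q_j\subset B(c_{j+1},Lr_j)$ with $L\la1$, and that the ratios $r_i/r_j$ are at most $n^C$. The disks $B(c_{j+1},r_j/2)$ are disjoint. So, for each of the $O(\log n)$ dyadic sizes of $r_j$, a point lies in at most $CL^2$ of the $Q_j$.
\end{proof}

By (1), (2) and the length-area inequality, we obtain:
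\begin{equation}\label{eq:la}
\parbox{0.82\textwidth}{for any cell and any Borel conformal metric of area $\mathcal E$, some $Q_j$ contains an essential Jordan curve of length $\la\sqrt{\mathcal E/n}$.}
\end{equation}

\begin{lemma}\label{lem:x0}
We have $0\leq x_0\la b$. In particular $\psi(\{\re\tau<-C\})\subset H$.
\end{lemma}

\begin{proof}
We have $x_0\geq0$ because $o\notin D$. The last assertion then follows from Lemma~\ref{lem:lin}.

Suppose that $\psi$ is injective on $\{\re\tau<x\}$ with $x>0$, and let $D_x\ni\alpha$ be the corresponding disk. Every solution of $\psi(\tau)=c_1$ is a critical point of $\psi$, so $c_1\notin D_x$. We claim that $f^j(\mathcal N)\not\subset D_x$ for $j\leq n$. Otherwise the identity $\psi(\psi^{-1}(f^jz)-j\mu)=z$, valid near $z_1$, would hold on $\mathcal N$ and put $c_1$ in $D_x$. On the other hand, $f^j(z_1)\in D$.

Every essential curve in an annulus of the critical cell therefore meets both $D$ and $\C\setminus D_x$. Apply \eqref{eq:la} to the metric $|d\tau|$ on $D_x\setminus D$. This gives $x\la\sqrt{x/n}$, that is, $x\la1/n$. By Lemma~\ref{lem:lin}(3), $x_0\la b+1/n$. Finally $1/n\la q\ell\leq Cb$.
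\end{proof}

\section{Size of the limbs}\label{sec:size}

\subsection{Counting the rays through a cell}

We keep the assumptions of Section~\ref{sec:model}. The quantity to be improved is
\[W=\max_{n\leq k\leq q}\frac{q}{k}E(k).\]
By \eqref{eq:step} and Lemma~\ref{lem:lin}(1),
\begin{equation}\label{eq:W}
T^2\la W\leq Cq,\qquad b\leq W/q.
\end{equation}

\begin{lemma}\label{lem:count}
Each cell meets $\la W/\sqrt T$ of the rays.
\end{lemma}

\begin{proof}
Fix a cell $Q$. We construct $q$ barriers from $\alpha$ to infinity, and a metric in which crossing them is expensive.

\medskip\noindent{\bf The barriers.}
Let $n\leq m<q$. Turn counterclockwise from the sector of generation $m$ until the first sector of generation $m'<m$. We call $m'$ the \emph{parent} of $m$. By \eqref{eq:width}, an equipotential arc of depth $m$ and angular length at most $2^{1-m}$ joins $G_m(o)$ to one of the points $G_{m'}(y^\pm_{m-m'})$. Continue to $G_{m'}(o)$ along a geodesic of that sector, whose length is at most $E(m)$. These two arcs form the \emph{link} of $m$.

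For $0\leq m<q$, the \emph{barrier} of $m$ starts with the path $\bigcup_{k\geq0}G^{m+kq}(\xi)$ from $\alpha$ to $G_m(o)$. It then follows links from parent to parent until it reaches a generation less than $n$. It ends along an external ray, at depths less than $n$.

By \eqref{eq:gap}, each barrier stays within $CAT$ consecutive sectors, and the link of $m$ belongs to at most $3Aq/m$ barriers. If $m_1<m_2$ have the same parent, their indices differ by at most $3Aq/m_1$. Then $m_2-m_1\geq m_1/(6A^2)$ by \eqref{eq:sep}. So each generation is the parent of $\la1$ others.

\medskip\noindent{\bf The metric.}
Consider an arc of hyperbolic length $l$ in a simply connected domain $\Omega$. Associate with it the hyperbolic metric of $\Omega$ restricted to the $1$-neighborhood of the arc. This metric has area at most $C(l+1)$. It gives length at least $1$ to any curve that meets the arc and leaves $\Omega$.

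For the geodesic part of a link, take $\Omega$ to be its sector. For the equipotential part, take a box of depths $(m-1,m+1)$ and angular width $2^{3-m}$ centered on it. By \eqref{eq:gap}, this box meets at most $CAT$ rays. Multiply the metrics of each link by the number of barriers containing it, and add. The supports have overlap $\la1$, so the area of the sum is
\[\la\sum_{n\leq m<q}\Bigl(\frac qm\Bigr)^2E(m)\la qW.\]

It remains to treat the arcs $G^{m+kq}(\xi)$. By Lemma~\ref{lem:lin}, such an arc is the image under $\psi$ of a set on which $\re\tau=x_0-kq\ell+O(b)$. By Lemmas~\ref{lem:cells}(4) and~\ref{lem:x0}, for each $m$ the number of $k$ for which it meets $\bigcup Q_j$ is
\[\la\frac{b}{q\ell}\la\frac W{T^2}.\]
Each of these arcs has length at most $W$ in its sector. In each sector, add the hyperbolic metric restricted to the $1$-neighborhood of their union. By \eqref{eq:W}, the resulting metric has total area
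\[\mathcal E\la qW+\frac{qW^2}{T^2}\la\frac{qW^2}{T^2}.\]

\medskip\noindent{\bf Conclusion.}
By \eqref{eq:la}, some $Q_j$ contains an essential Jordan curve of length $\la W/\sqrt T$. Suppose that it meets $V$ rays, with $V>CAT$. It avoids $\alpha$, so it traverses at least $V-1$ consecutive sectors, and meets at least $V-CAT$ barriers. By Lemma~\ref{lem:cells}(3), it does not meet their final external rays. It is contained in no sector and in none of the boxes. So each barrier that it meets contributes at least $1$ to its length. Hence
\[V\la T+W/\sqrt T\la W/\sqrt T.\]
Every ray meeting $f^j(Q)$ meets the curve, and $f^j$ permutes the rays. The same bound therefore holds for $Q$.
\end{proof}

\subsection{Proof of the main estimate}\label{sub:proof}

\noindent{\bf The index is almost linear.}
Let $\iota:\C\to\mathbb R$ be the real linear form with $\iota(\mu)=p$ and $\iota(2\pi i)=q$:
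\[\iota(\tau)=\frac q{2\pi}(\im\tau-\sigma\re\tau),\qquad\sigma=\frac{\im\mu-2\pi p/q}{\ell}.\]
By \eqref{eq:hyp}, $|\sigma|\la1$. Let $\tau_*$ be the coordinate of a point on the ray of index $0$. For each $\nu\in\Lambda$, the point $\psi(\tau_*+\nu)$ lies on the ray of index $\iota(\nu)$. Every inner cell contains such a point. The critical cell contains $z_1=\psi(\tau_1)$, and also $c_1$, whose index is $p$.

Cells are connected and avoid $\alpha$, and $\iota$ varies by $\la T$ on a disk of radius $r$. So Lemma~\ref{lem:count} gives a number $V$ with $T\leq V\la W/\sqrt T$ such that, modulo $q$:
\begin{itemize}
\item every point of $\mathcal N$ has index within $V$ of $p$;
\item for $\re\tau\leq-3r$, the point $\psi(\tau)$ has index within $V$ of $p+\iota(\tau-\tau_1)$.
\end{itemize}
Put $N=\lfloor q/(20AV)\rfloor$. Then $N<n$. Also $N\geq2$, because $W\leq Cq$ and $T$ is large. By \eqref{eq:sep},
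\begin{equation}\label{eq:far}
\text{$jp$ is at distance at least $10V$ from $0$ for $1\leq j\leq N$.}
\end{equation}

\medskip\noindent{\bf Short paths between preimages of $\alpha$.}
We claim that
\begin{equation}\label{eq:claim}
d_H(\alpha,G_m(-\alpha))\la1\qquad(1\leq m\leq N).
\end{equation}
Go from $\alpha$ to $z_1$ along the image of the half-line $\iota(\tau-\tau_1)=0$, $\re\tau\leq\re\tau_1$. Then go to $c_1$ along $\chi(I)$. On this path the index is within $V$ of $p$. Its preimage is a path from $\alpha$ to $-\alpha$ through $0$, on which the index is within $V$ of $0$. By \eqref{eq:far}, the large sector formed by these indices and their neighbors pulls back conformally $m$ times around $\alpha$, avoiding $S_0$. We obtain a path $P$ from $\alpha$ to $G_m(-\alpha)$ through $G_m(0)$, which meets $\overline{S_0}$ only at $\alpha$.

Let $\beta$ and $\beta'$ be the branches of $f^{-m-1}$ on $D$ sending $\alpha$ to the two ends of $P$. Let $\mathcal N'$ be the component of $f^{-m-1}(\mathcal N)$ containing $G_m(0)$. By \eqref{eq:far}, $\mathcal N$ contains none of $c_2,\dots,c_{m+1}$. So $\mathcal N'\to\mathcal N$ is a double covering branched at $c_1$. By \eqref{eq:N}, the points $\beta(z_1)$ and $\beta'(z_1)$ are at distance $\la1$ in $\mathcal N'$.

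Let $J\ni0$ be the maximal interval of reals at distance more than $3V$ from $mp+q\Z$, and let
\[\mathcal T=\{\re\tau<-3r,\ \iota(\tau-\tau_1)\in J\}.\]
The sets $\mathcal N$ and $\psi(\mathcal T)$ avoid $\partial S_{(m+1)p}=f^{m+1}(\partial S_0)$. Hence $\mathcal N'$, $\beta\psi(\mathcal T)$ and $\beta'\psi(\mathcal T)$ avoid $\partial S_0$. They are connected and meet $P$, so they lie in $\C\setminus S_0\subset H$.

Let $D_0=\psi(\{\re\tau<-C_0\})\cup\{\alpha\}\subset H$ be given by Lemma~\ref{lem:x0}. Then $\beta(D_0)\subset D_0\subset H$. Also $\beta'(D_0)\subset G_m(-D_0)\subset H$, because $-D_0\subset S_0$.

Let $\tau_2$ be the point on the midline of $\mathcal T$ with real part $-C_0-1$, and let $z_2=\psi(\tau_2)$. Up to a shear of size $|\sigma|$, the domain $\mathcal T$ is a straight half-strip of width at least $\pi$. The point $\tau_1$ is at distance $\ga1/q$ from its boundary. So $d_{\mathcal T}(\tau_1,\tau_2)\la1$. Moreover $d_{D_0}(\alpha,z_2)\leq C$. Consecutive points of the chain
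\[\alpha,\quad\beta(z_2),\quad\beta(z_1),\quad\beta'(z_1),\quad\beta'(z_2),\quad G_m(-\alpha)\]
are thus at distance $\la1$ in $H$. This proves \eqref{eq:claim}.

\medskip\noindent{\bf Closing the estimate.}
By \eqref{eq:claim} and Lemma~\ref{lem:E}(2), $E(N)\la1$. By Lemma~\ref{lem:E}(1), $E(k)\la k/N$ for $N\leq k\leq q$. Therefore
\[W\la\frac qN\la V\la\frac W{\sqrt T}.\]
So $T\la1$, which is Proposition~\ref{prop:main}.\hfill$\Box$

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

We use two more classical facts \cite{DH,Hu}. The widths $1/(2^q-1)$ of all the wakes add up to $1$. For each irrational $\theta\in(0,1)$, exactly one parameter ray $\mathcal R_\theta$ lies between the wakes of the rationals smaller than $\theta$ and those of the larger ones, and it lands at $\mu=2\pi i\theta$.

The rationals between two Farey neighbors of denominators $q_1,q_2$ have denominators $iq_1+jq_2$ with $i,j\geq1$. Hence
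\begin{equation}\label{eq:farey}
\text{the wakes between them have total width at most $C2^{-q_1-q_2}$.}
\end{equation}
Also, $\mu$ maps the universal covering of $\C\setminus M$ into the right half-plane. So along a path of bounded hyperbolic length in $\C\setminus M$, the number $\ell$ changes by a bounded factor and $\mu$ changes by $O(\ell)$. This applies to an equipotential arc of angular length $O(2^{-d})$ on which the critical point has depth $d$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ and $\lambda'$ be the multipliers at the root and at the other end of the arc of Lemma~\ref{lem:arc}. The two parameters are at distance $|\lambda-\lambda'|\,|2-\lambda-\lambda'|/4$. We have
\[\re(2-\lambda-\lambda')\geq1-\cos(2\pi p/q)\geq1/(CA^2).\]
This gives the lower bound.

For the upper bound, let $n=\lfloor q/(A\log q)^{C_1}\rfloor$, with $C_1$ a large absolute constant. We may assume that $n/A^2$ is large, since otherwise the bound follows from $\diam M\leq4$. Let $\theta$ be either of the numbers
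\[[0;a_1,\dots,a_k,1,1,\dots],\qquad[0;a_1,\dots,a_k-1,1,1,1,\dots].\]
They lie on opposite sides of $p/q$, within $1/q^2$ of it, and between its two Farey parents.

Put $\ell_1=1/(n^2\log^3n)$. Follow $\mathcal R_\theta$ towards its landing point, and let $c^*$ be the last point where $\ell=\ell_1$. The last two convergents of $\theta$ with denominators at most $n$ lie on opposite sides of $\theta$, and their denominators are at least $n/(A+1)^2$. Their arcs from Lemma~\ref{lem:arc} cross the strip $0<\re\mu\leq\ell_1$. These arcs lie in $M$, so the ray cannot meet them. Hence
\begin{equation}\label{eq:tail}
|\mu-2\pi i\theta|\leq CA^4/n^2\quad\text{from $c^*$ to the landing point.}
\end{equation}

We claim that the depth $d$ of the critical point at $c^*$ is less than $q$. Suppose not. Consider the two neighbors of $\theta$ in the Farey sequence of order $\lfloor d\rfloor-10$, and let $p'/q'$ be the one with the larger denominator. It has type $A$ and satisfies
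\[q'+10\leq d\leq2q'+11,\qquad|\theta-p'/q'|\leq CA/q'^2.\]
In particular $q'\geq q/3\geq n$. By \eqref{eq:farey}, an equipotential arc of angular length $O(2^{-d})$ joins $c^*$ to an edge parameter of the $p'/q'$-wake. By \eqref{eq:tail}, this parameter satisfies \eqref{eq:hyp}. Proposition~\ref{prop:main} gives $q/3\leq n(A\log n)^C$, which is false when $C_1$ is large. This proves the claim.

So \eqref{eq:tail} holds on both rays from depth $q$ onwards. By \eqref{eq:farey}, the equipotential arc joining them at depth $q$ has angular length $O(2^{-q})$. This arc, the two tails, and the arc of the cardioid between their landing points form a closed curve of diameter at most $CA^4/n^2$. The closed region that it bounds contains $L_{p/q}$. The upper bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) If $p/q$ has a partial quotient larger than $A$, then some convergent $r/s$ with $s<q$ satisfies $0<|ps-rq|<q/(As)$. For given $s$, this holds for at most $2q/(As)$ values of $p$. So there are at most $2q(1+\log q)/A$ such fractions. Take $A=\log^3q$, and note that there are at least $q/(C\log q)$ reduced fractions of denominator $q$.

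(2) The partial quotients of $\theta$ satisfy $a_{j+1}=q_j^{o(1)}$. This holds for almost every $\theta$ by the Borel--Cantelli lemma, and for algebraic $\theta$ by Roth's theorem. Apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
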